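# Every finitely generated group is a direct factor of a group with a generic Cantor action

Claude

*Autonomous unpublished manuscript*

**Abstract.** A countable group has the strong topological Rokhlin property (STRP) if one of its actions on the Cantor space has a comeager conjugacy class. We prove that for every finitely generated group $\Gamma$ there is a 2-generated solvable group $H$ such that $\Gamma\times H$ has the STRP. For direct products of two finitely generated non-amenable groups, we characterize the STRP in terms of the word problem alone. We deduce that the STRP is not preserved by quasi-isometries, finite central extensions or free products. We also extend Doucha's equivalence between the STRP and generic shadowing to all countable groups.

## 1. Introduction

### Previous results

Kechris and Rosendal [KR] proved that $\mathbb Z$ has the STRP, and Kwiatkowska [K] proved it for finitely generated free groups. Doucha [D, Theorem A] showed that a countable group has the STRP if and only if its projectively isolated subshifts are dense. For finitely generated groups, he showed that this is also equivalent to genericity of shadowing. He deduced the STRP for free products of finitely many finite or cyclic groups. To my knowledge, every previously known group with the STRP is virtually free.

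The STRP is known to fail for:

- $\mathbb Z^d$ with $d\ge2$ (Hochman [H2]);
- finitely generated nilpotent groups that are not virtually cyclic, and many recursively presented products of three groups [D, Theorem C];
- amenable groups that are not finitely generated (Doucha, Melleray and Tsankov [DMT]);
- finitely generated recursively presented groups with a nonempty subshift of finite type having no computable point, including every recursively presented product of two infinite finitely generated groups (Carrasco-Vargas [CV]).

Carrasco-Vargas [CV, §4] asks whether *every* product of two infinite finitely generated groups fails to have the STRP. Doucha [D, §7] asks for more groups with the STRP. He also asks whether it is invariant under commensurability, virtual isomorphism or quasi-isometry.

### New results

**Theorem 1.** *Let $\mathcal G$ be a countable family of finitely generated groups. There is a 2-generated solvable group $H$, of derived length at most 5 and mapping onto $\mathbb Z\wr\mathbb Z$, such that $\Gamma\times H$ has the STRP for every $\Gamma\in\mathcal G$.*

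This has three immediate consequences.

- Every countable group embeds in a finitely generated group with the STRP, since it embeds in some finitely generated $\Gamma$.
- There are continuum many finitely generated solvable groups with the STRP. Indeed, there are continuum many finitely generated solvable $\Gamma$, and a countable group contains only countably many of them.
- Carrasco-Vargas's question has a negative answer. The example $\mathbb Z\times\mathbb Z\times H$ shows that recursive presentability cannot be dropped from his theorem or from [D, Theorem C].

The next theorem needs some terminology. A set $A$ is *enumeration reducible* to $W$, written $A\le_e W$, if there is a computably enumerable set $\Psi$ of pairs $(n,D)$, with $D$ finite, such that
$$A=\Psi(W):=\{n:(n,D)\in\Psi\text{ for some }D\subseteq W\}.$$
Call $A$ *$W$-decidable* if both $A$ and its complement are $\le_e W$. Call a subset of $2^{\mathbb N}$ *$W$-closed* if its complement is the union of a family of clopen sets that is $\le_e W$. The *word problem* of a finitely generated group is the set of words representing the identity. Its enumeration degree does not depend on the generating set.

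**Theorem 2.** *Let $G$ be a direct product of two finitely generated non-amenable groups, with word problem $W$. Then $G$ has the STRP if and only if every nonempty $W$-closed subset of $2^{\mathbb N}$ contains a point whose Turing jump is $W$-decidable.*

Both cases occur: $F_2\times F_2$ fails the condition, while $F_2\times F_2\times H$ satisfies it for suitable $H$. The condition strengthens the $\langle\text{self}\rangle$-PA property of enumeration degrees studied in [GKMS].

**Theorem 3.** *There is a finitely generated group $G$ with the STRP such that:*

1. *some central extension $\widetilde G$ of $G$ with kernel $\mathbb Z/2$ does not have the STRP;*
2. *$G\times\mathbb Z/2$ has the STRP, and has a Cayley graph isomorphic to one of $\widetilde G$;*
3. *$G*\mathbb Z$ does not have the STRP.*

This answers Doucha's questions on virtual isomorphism and quasi-isometry negatively. Commensurability does preserve the STRP among finitely generated groups (Lemma 2.2). That argument is routine, and I claim no priority for it.

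Finally, we remove the finite generation hypothesis from [D, Theorem A].

**Theorem 4.** *A countable group has the STRP if and only if shadowing is generic among its Cantor actions.*

We do not decide whether a group with the STRP must be finitely generated, or whether a recursively presented one must be virtually free.

## 2. Preliminaries

A group $G$ acts on $A^G$ by $(gx)(h)=x(hg)$. For finite $A$, a *subshift* is a closed invariant subset $X\subseteq A^G$. We write $X_E=\{x|_E:x\in X\}$ for finite $E\subseteq G$.

A *subshift of finite type* (SFT) is defined by finitely many *local rules*, that is, conditions on $(x(eg))_{e\in E}$ imposed for all $g$. A $G$-system is *sofic* if it is a factor of a $G$-SFT. If $G=F/N$, we identify $A^G$ with the set of $N$-fixed points of $A^F$.

A nonempty subshift $X$ is *projectively isolated* if there are an SFT $Y$, a factor map $\varphi:Y\to X$ and nonempty clopen sets $U_1,\dots,U_m\subseteq Y$ such that every subshift of $Y$ meeting all the $U_i$ maps onto $X$. We call $(Y,\varphi,(U_i))$ a *witness*. This agrees with the definition in [D], because the subshifts of an SFT that meet finitely many given clopen sets form an open set of subshifts, and such open sets form a basis.

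**Doucha's criterion** [D, Theorem 3.1]. *A countable group $G$ has the STRP if and only if, for every nonempty subshift $X\subseteq A^G$ and every finite $E\subseteq G$, there is a projectively isolated $X'\subseteq A^G$ with $X'_E=X_E$.*

Equivalently, given finitely many nonempty clopen subsets of a nonempty SFT, some projectively isolated subshift of that SFT meets all of them.

Call $X$ *$E$-minimal* if no proper subshift $X'\subsetneq X$ has $X'_E=X_E$.

**Lemma 2.1.** *Every subshift $X$ contains an $E$-minimal subshift $X'$ with $X'_E=X_E$. Every nonempty $E$-minimal sofic subshift is projectively isolated.*

*Proof.* The first claim follows from Zorn's lemma and compactness. For the second, take any factor map from an SFT, and let the $U_i$ be the preimages of the nonempty $E$-cylinders. ∎

**Lemma 2.2.** *Let $G$ be finitely generated and let $K\le G$ have finite index.*

(a) *If $G\to Q$ is onto with finitely generated kernel, then every $Q$-SFT is a $G$-SFT.*

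(b) *A $G$-system is sofic over $G$ if and only if it is sofic over $K$.*

(c) *$G$ has the STRP if and only if $K$ does.*

*Proof.* (a) Lift the rules, and add $x(ng)=x(g)$ for each generator $n$ of the kernel.

(b) Write $G=\bigsqcup_i t_iK$. The recoding $x\mapsto\big(k\mapsto(x(t_ik))_i\big)$ shows that every $G$-SFT is a $K$-SFT.

Conversely, let $Y$ be a $K$-SFT. Extend its points by a new symbol $*$ outside $K$, and put $\operatorname{Ind}Y=GY=\bigsqcup_i t_iY$. This subshift is defined by two conditions: the positions not carrying $*$ form one right coset of $K$, and the rules of $Y$ hold at those positions. The first condition is local, because the normal core of $K$ is finitely generated and has finite index. So $\operatorname{Ind}Y$ is a $G$-SFT. Every continuous $K$-map from $Y$ to a $G$-system extends to a continuous $G$-map on $\operatorname{Ind}Y$. This proves (b).

(c) Suppose that $K$ has the STRP. Let $X$ be a nonempty $G$-SFT with given nonempty clopen subsets. Choose a projectively isolated $K$-subshift $X_0\subseteq X$ meeting them, with witness $(Y,\varphi,(U_j))$. Extending $\varphi$ to $\operatorname{Ind}Y$ gives a witness for the $G$-subshift $GX_0$.

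Suppose that $G$ has the STRP. Let $X$ be a nonempty $K$-SFT with given nonempty clopen subsets. Choose a projectively isolated $Z\subseteq\operatorname{Ind}X$ meeting them, with witness $(Y,\varphi,(U_j))$. The set $Y_0=\varphi^{-1}(X)$ is clopen and $K$-invariant, so it is a $K$-SFT. After shrinking and translating the $U_j$, we may assume that they lie in $Y_0$. If a $K$-subshift $Y'\subseteq Y_0$ meets all the $U_j$, then $\varphi(GY')=Z$, and so $\varphi(Y')=Z\cap X$. Thus $Z\cap X$ is projectively isolated over $K$. ∎

## 3. Making an arbitrary subshift sofic

We store the forbidden patterns of a subshift in the relations of a solvable group. The Toeplitz coding below is standard in simulation theorems such as [H1]. The use of commutators to recognize words is familiar from [B].

**Proposition 3.1.** *Let $F$ be free on a finite set $S$, and let $X\subseteq A^F$ be a nonempty subshift. There is a finitely generated solvable group $B$, of derived length at most 4 and with finite abelianization, with the following property. If $P$ is any quotient of $F$ through which the action on $X$ factors, and $m\ge2$, then $X$ is sofic over $P\times B^m$, where $B^m$ acts trivially.*

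*Proof.* **Step 1: coding points by sequences.** Let $v$ be the valuation on the 2-adic integers $\mathbb Z_2$, and let $C$ be a finite set. Say that $y\in(C\times\{0,1\})^{\mathbb Z}$ *codes* $\omega\in C^{\mathbb N}$ if there is $\xi\in\mathbb Z_2$ such that
$$y(n)=(\omega(k),\,k\bmod 2)\qquad\text{whenever } v(n+\xi)=k<\infty .$$
The set of such pairs $(y,\omega)$ is closed, since $\mathbb Z_2$ is compact. If $y$ codes $\omega$, then so do its shift $(\sigma y)(n)=y(n+1)$, its inverse shift, and its reversal $(\rho y)(n)=y(-n)$.

A sequence $y$ codes at most one $\omega$. Suppose that $\xi\ne\xi'$ both fit the parity bits of $y$, and put $k=v(\xi-\xi')$. Choose $n\in\mathbb Z$ with $v(n+\xi)=k+1$. Then $v(n+\xi')=k$, a contradiction. So $y$ determines $\xi$. It then determines $\omega$, because $v(n+\xi)$ takes every finite value.

Identify $A^F$ with $A^{\mathbb N}$. Put $S_0=S\cup\{1\}$ and $\Sigma=A^{S_0}\times\{0,1\}$. Let $T\subseteq\Sigma^{\mathbb Z}$ consist of the sequences that code $(sx)_{s\in S_0}\in(A^{S_0})^{\mathbb N}$ for some $x\in X$, and write $\delta(y)=x$. Then $T$ is a reversal-invariant $\mathbb Z$-subshift. The map $\delta:T\to X$ is shift-invariant, and it is continuous because its graph is closed.

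For a letter or sequence over $\Sigma$, a superscript $s$ denotes its $s$-coordinate together with its parity bit. Thus $y^s$ codes $s\,\delta(y)$ for every $y\in T$.

**Step 2: the group.** The infinite dihedral group $D=\langle\sigma,\rho\rangle$ acts on $T$. Let $\mathfrak S_3$ be the symmetric group on three letters, and form $C(T,\mathfrak S_3)\rtimes D$, where $C(T,\mathfrak S_3)$ is the group of continuous functions. This semidirect product has derived length at most 4. It acts on $T\times\mathfrak S_3$ by
$$h(y,\gamma)=(y,h(y)\gamma),\qquad d(y,\gamma)=(dy,\gamma).$$
For $a\in\Sigma$ and a transposition $\tau$, let $h_{a,\tau}(y)=\tau$ if $y(0)=a$, and $h_{a,\tau}(y)=1$ otherwise. Define
$$B=\langle\rho,\ \sigma\rho,\ \text{all }h_{a,\tau}\rangle,\qquad B_0=\langle\sigma,\ \text{all }h_{a,\tau}\rangle .$$
The generators of $B$ have order at most 2, so its abelianization is finite. Since $\rho$ inverts $\sigma$ and commutes with each $h_{a,\tau}$, we have $[B:B_0]=2$. Let $\pi_0:B_0\to\mathbb Z$ send $\sigma$ to $1$ and each $h_{a,\tau}$ to $0$.

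*Claim.* A sequence $y\in\Sigma^{\mathbb Z}$ lies in $T$ if and only if there is $u:B_0\to\mathfrak S_3$ such that, for all $b,a,\tau$,
$$u(\sigma b)=u(b),\qquad u(h_{a,\tau}b)=\begin{cases}\tau u(b)&\text{if }y(\pi_0(b))=a,\\ u(b)&\text{otherwise.}\end{cases}\tag{1}$$

If $y\in T$, let $u(b)$ be the second coordinate of $b(y,1)$. The first coordinate is $\sigma^{\pi_0(b)}y$, so (1) holds.

Conversely, suppose that $u$ satisfies (1). The free group on the symbols $\sigma,h_{a,\tau}$ acts on all of $\Sigma^{\mathbb Z}\times\mathfrak S_3$ by the formulas above. Write $\bar w\in B_0$ for the image of a word $w$. Induction on the length of $w$ gives
$$w(y,u(1))=(\sigma^{\pi_0(\bar w)}y,\ u(\bar w)).\tag{2}$$

A product $w$ of conjugates $\sigma^{-i}h_{a,\tau}^{\pm1}\sigma^i$ acts through a function $\hat w:\Sigma^{\mathbb Z}\to\mathfrak S_3$, and $\bar w=\hat w|_T$. For every cylinder $V\subseteq\Sigma^{\mathbb Z}$, some such $\hat w$ equals a 3-cycle on $V$ and equals $1$ elsewhere. For $V=\Sigma^{\mathbb Z}$ this holds because $\prod_a h_{a,\tau}$ gives the constant function $\tau$. To add a condition $y(i)=a$ to the cylinder, take the commutator with $\sigma^{-i}h_{a,\tau}\sigma^i$. This works because the commutator of a 3-cycle and a transposition is a 3-cycle.

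If $y\notin T$, choose a cylinder $V\ni y$ disjoint from $T$. The corresponding word has $\bar w=1$ and $\hat w(y)\ne1$, contradicting (2). This proves the claim.

**Step 3: the SFT.** Let $R=B_0\times B_0$, and put $\pi(b,b')=\pi_0(b)+\pi_0(b')$. The kernel of $\pi$ is generated by the finitely many elements
$$(\sigma,\sigma^{-1}),\qquad(h_{a,\tau},1),\qquad(1,h_{a,\tau}).$$
Indeed, conjugating the last two kinds by powers of the first gives generators of $\ker\pi_0\times\ker\pi_0$, and the first generates the remaining quotient.

Let $Y$ consist of the configurations $(z,u):P\times R\to\Sigma\times\mathfrak S_3$ obeying the following local rules.

1. $z(p,kr)=z(p,r)$ for each of the above generators $k$ of $\ker\pi$.
2. $z(p,r)^s=z(sp,r)^1$ for $s\in S$.
3. $u(p,\sigma b,b')=u(p,b,b')$. Also, $u(p,h_{a,\tau}b,b')$ equals $\tau u(p,b,b')$ if $z(p,b,b')=a$, and equals $u(p,b,b')$ otherwise.

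Rule 1 says that $z(p,r)=y_p(\pi(r))$ for some sequences $y_p\in\Sigma^{\mathbb Z}$. Apply the claim separately for each $(p,b')$, to the sequence $\sigma^{\pi_0(b')}y_p$. It shows that a layer $u$ obeying rule 3 exists exactly when every $y_p$ lies in $T$. Rule 2 and the uniqueness in Step 1 then give $\delta(y_{sp})=s\,\delta(y_p)$, so $\delta(y_p)=p\,\delta(y_1)$.

Translation by $(p,r)$ replaces $y_1$ by $\sigma^{\pi(r)}y_p$. Hence $(z,u)\mapsto\delta(y_1)$ is a continuous equivariant map $Y\to X$. To see that it is onto, take $x\in X$, fix $\xi\in\mathbb Z_2\setminus\mathbb Z$, and let each $y_p$ code $(spx)_{s\in S_0}$ using this same $\xi$.

So $X$ is sofic over $P\times B_0^2$. By Lemma 2.2(a) it is sofic over $P\times B_0^m$, and by Lemma 2.2(b) over $P\times B^m$. ∎

## 4. Proof of Theorem 1

We build a 2-generated group that contains, up to finite index, each of infinitely many groups $B^m$ as a direct factor. The sparse placement of generators in a wreath product goes back to Neumann and Neumann [NN].

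Let $\Phi$ be free on $t,f$. Let $\theta_0:\Phi\to M_0=\mathbb Z\wr\mathbb Z$ send $t$ to the shift and $f$ to a generator of the lamp group at position $0$.

**Lemma 4.1.** *Let $B=\langle b_1,\dots,b_d\rangle$, let $\ell\ge1$, and put $m=2^{d+2}\ell$. Define $\theta:\Phi\to B\wr\mathbb Z/m$ by sending $t$ to the shift, and $f$ to the function with value $b_i$ at position $2^i\ell$ for $1\le i\le d$ and value $1$ elsewhere. Put $f_i=t^{-2^i\ell}ft^{2^i\ell}$.*

(a) *Every word in $\ker\theta_0$ of length less than $\ell/2$ lies in $\ker\theta$.*

(b) *The normal closure in $\theta(\Phi)$ of the elements $\theta([f_i,f_k])$, $i\ne k$, is $[B,B]^m$.*

*Proof.* (a) Such a word is a product of elements $t^nf^{\pm1}t^{-n}$ with $|n|<\ell/2$, and the exponents sum to zero for each $n$. For distinct $n$, their images under $\theta$ are supported on distinct residue classes modulo $\ell$. These images therefore commute, and the product is trivial.

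(b) The function $\theta(f_i)$ has value $b_a$ at position $(2^a-2^i)\ell$. Suppose that $i\ne k$ and $(2^a-2^i)\ell\equiv(2^c-2^k)\ell\pmod m$. By the choice of $m$ we get $2^a+2^k=2^c+2^i$, which forces $a=i$ and $c=k$. So $\theta([f_i,f_k])$ equals $[b_i,b_k]$ at position $0$ and is trivial elsewhere.

Conjugation by $\theta(f_a)$ acts at position $0$ as conjugation by $b_a$. We thus obtain all of $[B,B]$ at position $0$, and conjugation by $\theta(t)$ gives the other positions. ∎

### Tasks

We may assume that $\mathcal G$ is nonempty. For each $\Gamma\in\mathcal G$, fix a finite generating set, and let $F_\Gamma$ be free on this set together with $t,f$.

A *task* is a tuple $(\Gamma,A,E,\Pi)$, where $\Gamma\in\mathcal G$, $A=\{1,\dots,n\}$ for some $n$, $E\subseteq F_\Gamma$ is finite, and $\emptyset\ne\Pi\subseteq A^E$. A quotient of $F_\Gamma$ *realizes* the task if it has a subshift $X$ with $X_E=\Pi$. If a group realizes a task, so does every quotient of $F_\Gamma$ lying above it. Enumerate the tasks by $j=1,2,\dots$

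### Construction

We define homomorphisms $\theta_j:\Phi\to M_j=B_j\wr\mathbb Z/m_j$ and finite sets $Q_j\subseteq\Phi$ such that
$$Q_j\subseteq\ker\theta_k\qquad\text{for all }k\ge0\text{ with }k\ne j.\tag{3}$$
Let $H_{j-1}$ be the image of $\Phi$ in $M_0\times\dots\times M_{j-1}$, and let $(\Gamma,A,E,\Pi)$ be task $j$.

**Case 1: $\Gamma\times H_{j-1}$ does not realize the task.** Let $Y\subseteq A^{F_\Gamma}$ be the SFT with allowed patterns $\Pi$. A quotient $F_\Gamma/N$ realizes the task exactly when the compact set of $N$-fixed points of $Y$ meets the cylinder of every pattern in $\Pi$.

The kernel of $F_\Gamma\to\Gamma\times H_{j-1}$ is the directed union of the kernels of the maps $F_\Gamma\to\Gamma\times(\Phi/\langle\!\langle Q\rangle\!\rangle)$, where $Q$ ranges over the finite subsets of $\ker(\Phi\to H_{j-1})$. By compactness, there is such a finite set $Q_j$ for which $\Gamma\times(\Phi/\langle\!\langle Q_j\rangle\!\rangle)$ does not realize the task. Let $M_j$ be trivial, with $m_j=1$.

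**Case 2: $\Gamma\times H_{j-1}$ realizes the task.** By Lemma 2.1, choose an $E$-minimal subshift $X_j$ over this group with $(X_j)_E=\Pi$. Let $B_j$ be given by Proposition 3.1 for $X_j\subseteq A^{F_\Gamma}$.

Choose a multiple $\ell$ of $m_1\cdots m_{j-1}$ that exceeds twice the length of every word in $Q_1\cup\dots\cup Q_{j-1}$. Define $m_j$ and $\theta_j$ by Lemma 4.1, and put $Q_j=\{[f_i,f_k]:i\ne k\}$.

By Lemma 4.1(a), $\theta_j$ kills all the earlier sets $Q_i$. The map $\theta_0$ kills $Q_j$, because the base of $\mathbb Z\wr\mathbb Z$ is abelian. For $1\le k<j$, the map $\theta_k$ kills $Q_j$ because $\theta_k(t^\ell)=1$. So (3) is maintained in both cases.

Let $H$ be the image of $\Phi$ in $\prod_{j\ge0}M_j$. It is 2-generated, has derived length at most 5, and maps onto $\mathbb Z\wr\mathbb Z$.

### Verification

Let $G=\Gamma\times H$, and suppose that $G$ realizes task $j=(\Gamma,A,E,\Pi)$. In Case 1, $H$ would be a quotient of $\Phi/\langle\!\langle Q_j\rangle\!\rangle$, which contradicts the choice of $Q_j$. So Case 2 occurred.

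Let $H^{(j)}$ be the image of $\Phi$ in $\prod_{k\ne j}M_k$, and put $P=\Gamma\times H^{(j)}$. Then $G\le P\times M_j$, and $G$ projects onto $P$. By (3) and Lemma 4.1(b), $G$ contains $1\times[B_j,B_j]^{m_j}$. This has finite index in $1\times M_j$, because $B_j$ has finite abelianization. Hence $G$ has finite index in $P\times M_j$.

The action of $F_\Gamma$ on $X_j$ factors through $\Gamma\times H_{j-1}$, and hence through $P$. Let $M_j$ act trivially on $X_j$. By Proposition 3.1, $X_j$ is sofic over $P\times B_j^{m_j}$. By Lemma 2.2(b), it is sofic over $P\times M_j$, and then over $G$. Since it is $E$-minimal, it is projectively isolated over $G$ by Lemma 2.1.

Thus every task for $\Gamma$ that $G$ realizes is realized by a projectively isolated $G$-subshift. By Doucha's criterion, $G$ has the STRP. ∎

## 5. Proof of Theorem 2

Write $G=F/W$, with $F$ free on a finite set $S$, and put $S_0=S\cup\{1\}$. We work in computably presented products of finite sets, such as $A^F$, $2^{\mathbb N}$ and $(2^{\mathbb N})^F$. The definition of "$W$-closed" applies to all of these. *Effectively closed* means the same without an oracle.

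For such a space $\Omega$, a *$G$-shift* is a closed invariant subset of $\Omega^G\subseteq\Omega^F$. The *language* $\mathcal L(X)$ of a closed set $X$ is the set of clopen sets that meet it. We use three elementary facts.

- If $X$ is $W$-closed, then the complement of $\mathcal L(X)$ is $\le_e W$, uniformly in a description of $X$. This follows from compactness. Consequently, computable images of $W$-closed sets are $W$-closed.
- Every $G$-SFT is $W$-closed, since $A^G\subseteq A^F$ is defined by the conditions $x(hw)=x(h)$ for $w\in W$ and $h\in F$.
- A set computable from a $W$-decidable set is $W$-decidable. Every $W$-decidable set is computable from $W$.

The first assertion of the next lemma relativizes an argument of [CV, §3].

**Lemma 5.1.** *Over any finitely generated group, a projectively isolated subshift $X$ has $W$-decidable language and contains finitely many orbits whose union is dense.*

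*Proof.* Let $(Y,\varphi,(U_i))$ be a witness. The map $\varphi$ is a block map, so it is computable. Hence the complement of $\mathcal L(X)$ is $\le_e W$.

For clopen $V$, the subshift
$$Y_V=\{y\in Y:\varphi(gy)\notin V\text{ for all }g\in F\}$$
is $W$-closed, uniformly in $V$. If $V$ misses $X$, then $Y_V=Y$. If $V$ meets $X$, then $\varphi(Y_V)\ne X$, so $Y_V$ misses some $U_i$. Thus $V\in\mathcal L(X)$ exactly when $Y_V$ misses some $U_i$. This gives $\mathcal L(X)\le_e W$.

Finally, choose $y_i\in U_i$. The union of their orbit closures maps onto $X$. ∎

From now on $G=G_1\times G_2$ with both factors non-amenable, and $S=S_1\cup S_2$, where $S_i$ generates $G_i$.

The next proposition is a relative form of the self-simulation theorem of Barbieri, Sablik and Salo [BSS]. Such an extension is noted in [BBSS]. We prove the form that we need. Step 2 is the construction of [BSS].

**Proposition 5.2.** *Every $W$-closed $G$-shift $X\subseteq\Omega^F$ is the image of a $G$-SFT under a computable equivariant map.*

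*Proof.* **Step 1: removing the oracle.** Write the complement of $X$ as $\bigcup\Psi(W)$. Let $\Omega'$ be the space of triples $(x,V,(c_w)_{w\in F})$, where $x\in\Omega^F$, $V\subseteq F$ and $c_w\in\{0,1,2\}^F$. The group $F$ acts computably on $\Omega'$ by shifting $x$ and every $c_w$, and fixing $V$.

Let $Z\subseteq\Omega'$ be the effectively closed set defined by
$$x\notin\bigcup\Psi(V),\qquad c_w(w)\ne c_w(1)\ \text{ for all }w\notin V.$$
Put
$$\widetilde X=\{\eta\in Z^G:\eta(sg)=s\,\eta(g)\text{ for all }s\in S,\ g\in G\}.$$
Sending $\eta$ to the first coordinate of $\eta(1)$ is computable and equivariant. We check that its image is $X$.

Let $\eta\in\widetilde X$ and $\eta(1)=(x,V,(c_w))$. Every $w\in W$ fixes $\eta(1)$, so $c_w(w)=c_w(1)$, and therefore $w\in V$. Thus $\Psi(W)\subseteq\Psi(V)$, and $x\in X$.

Conversely, let $x\in X$. For $w\notin W$, the graph on $G$ with edges $\{g,wg\}$ has no loops and has degree at most 2. Let $c_w$ be a proper 3-colouring of it. For $w\in W$, let $c_w$ be constant. Then $\eta(g)=g\,(x,W,(c_w))$ defines a point of $\widetilde X$ above $x$.

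Identify $\Omega'$ computably with $2^{\mathbb N}$. It now suffices to treat
$$\widetilde X=\{\eta\in(2^{\mathbb N})^G:(\eta(sg))_{s\in S_0}\in C\text{ for all }g\},$$
where $C\subseteq(2^{\mathbb N})^{S_0}$ is effectively closed.

**Step 2: a quadrant for each group element.** By non-amenability, there are finite sets $K_i\subseteq G_i$ and injections $\alpha_i,\beta_i:G_i\to G_i$ with disjoint images, such that $\alpha_i(g),\beta_i(g)\in K_ig$ for all $g$. Fix the $K_i$. The first layer of our SFT encodes an arbitrary such quadruple of maps, by writing the displacements $\alpha_i(g_i)g_i^{-1}$ and $\beta_i(g_i)g_i^{-1}$ at $(g_1,g_2)$. The required conditions are local.

For $g=(g_1,g_2)$ and $i,j\ge0$, put
$$q_g(i,j)=(\beta_1^i\alpha_1(g_1),\ \beta_2^j\alpha_2(g_2)).$$
The map $(g,i,j)\mapsto q_g(i,j)$ is injective, so these quadrants are disjoint.

The *right* and *upper neighbours* of a site $(h_1,h_2)$ are $(\beta_1(h_1),h_2)$ and $(h_1,\beta_2(h_2))$. The site is *left* if $h_1\in\alpha_1(G_1)$, and *bottom* if $h_2\in\alpha_2(G_2)$. These notions can be read locally from the first layer, and they have their usual meaning on each quadrant.

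Take a finite set of Wang tiles for $\mathbb N^2$, with boundary constraints, each tile carrying a data symbol in $\{0,1\}^{S_0}$. We can arrange that the bottom row and the left column of any tiling spell the same data sequence, and that the possible sequences are exactly the elements of $C$. To do so, make the data constant on antidiagonals. Then superimpose the standard space-time tiles of a Turing machine that starts at the corner, reads the bottom row, and halts exactly when its input is outside $C$. Omit the halting tiles.

In the second layer, every site is blank or carries a tile. The rules are as follows.

- Every site that is both left and bottom carries a tile.
- The right and upper neighbours of a tiled site are tiled, and the matching and boundary constraints hold.
- For $s\in S_2$, if $(h_1,\alpha_2(g_2))$ and $(h_1,\alpha_2(sg_2))$ are both tiled, then the $s$-bit of the first equals the $1$-bit of the second. The symmetric rule holds for $s\in S_1$.

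These rules are local. By the first two, the quadrant of $g$ spells some $(d_g^s)_{s\in S_0}\in C$. The third gives $d_g^s=d_{sg}^1$, using bottom rows for $s\in S_2$ and left columns for $s\in S_1$. Hence $g\mapsto d_g^1$ is a point of $\widetilde X$. It depends computably and equivariantly on the configuration.

Every $\eta\in\widetilde X$ arises in this way. Choose any first layer, tile the quadrant of $g$ with data $(\eta(sg))_{s\in S_0}$, and leave all other sites blank. ∎

### The condition implies the STRP

Let $X\subseteq A^F$ be a nonempty $G$-subshift, and let $E\subseteq F$ be finite. Represent each closed subset of $A^F$ by the ideal of clopen sets that miss it. The $G$-subshifts with the same $E$-patterns as $X$ correspond to the $F$-invariant ideals that

- contain exactly those $E$-cylinders that miss $X$, and
- contain $\{x:x(hw)\ne x(h)\}$ for all $h\in F$ and $w\in W$.

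These ideals form a nonempty $W$-closed set. By hypothesis, there is such a subshift $X^0$ for which the jump $\mathcal L(X^0)'$ is $W$-decidable.

List the clopen sets computably as $V_0,V_1,\dots$ If $X^n\setminus FV_n$ has the same $E$-patterns as $X$, call $n$ *active* and let $X^{n+1}=X^n\setminus FV_n$. Otherwise let $X^{n+1}=X^n$. Given the earlier decisions, failure of this test is computably enumerable in $\mathcal L(X^0)$, by compactness. So the set of active $n$ is computable from $\mathcal L(X^0)'$.

It follows that $X^*=\bigcap_nX^n$ is $W$-closed. By compactness, $X^*_E=X_E$.

The subshift $X^*$ is $E$-minimal. Otherwise, a proper subshift with the same $E$-patterns would miss some $V_n$ that meets $X^*$. This $n$ would be active, a contradiction.

By Proposition 5.2, $X^*$ is sofic. By Lemma 2.1, it is projectively isolated. So $G$ has the STRP.

### The STRP implies the condition

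Assume that $G$ has the STRP. Then the following holds.

> (†) Every nonempty $W$-closed $G$-shift contains a nonempty $G$-shift that has $W$-decidable language and finitely many orbits with dense union.

To see this, take the SFT from Proposition 5.2, choose a projectively isolated subshift of it, apply Lemma 5.1, and push forward by the computable map.

Let $C\subseteq2^{\mathbb N}$ be nonempty and $W$-closed. Apply (†) to the constant configurations with values in $C$. The language of a nonempty closed set computes its leftmost point, so $C$ contains a $W$-decidable point $x$. It remains to show that $x'$ is $W$-decidable.

For $n\ge1$, let $k_n\in\{1,2,\dots,\infty\}$ be the running time of the $n$th machine with oracle $x$, so that $x'=\{n:k_n<\infty\}$. Give $G$ the word metric $d(g,h)=|gh^{-1}|$. Define $T_n\subseteq\{0,\dots,n\}^G$ by two conditions:

- distinct nonzero letters never occur at distance less than $k_n$;
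- if $k_n<\infty$, then every ball of radius $4nk_n$ contains all the letters $1,\dots,n$.

As conditions on configurations over $F$, these are given by forbidden patterns that are computably enumerable in $x$, uniformly in $n$. Hence $\prod_nT_n$ is a $W$-closed $G$-shift.

Each $T_n$ is nonempty. If $k_n=\infty$, take the zero configuration. If $k=k_n<\infty$, choose $w_i\in G$ with $|w_i|=ik$ for $1\le i\le n$, and a maximal set $\mathcal N\subseteq G$ with pairwise distances at least $3nk$. Put the letter $i$ on $w_i\mathcal N$, and $0$ elsewhere. The marked positions are pairwise at distance at least $k$. Every point is within $3nk$ of $\mathcal N$, and so within $4nk$ of each nonzero letter.

Let $Z\subseteq\prod_nT_n$ be given by (†), with $m$ orbits whose union is dense. If $n\in x'$, then all $n$ nonzero letters occur in layer $n$ of $Z$. If $n\notin x'$, then each orbit uses at most one nonzero letter in that layer, so at most $m$ occur in $Z$.

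For $n>m$, the language $\mathcal L(Z)$ therefore decides whether $n\in x'$. So $x'$ is computable from $\mathcal L(Z)$, and is $W$-decidable. ∎

**Corollary 5.3.** *Let $G$ be a product of two finitely generated non-amenable groups. If its word problem $W$ is $W$-decidable, then $G$ does not have the STRP.*

*Proof.* The singleton $\{W\}$ is $W$-closed, but $W'$ is not computable from $W$. ∎

## 6. Proof of Theorem 3

Let $\Lambda=(\mathbb Z/2)\wr\mathbb Z$. By Theorem 1, choose $H$ such that
$$G=F_2\times F_2\times\Lambda\times H$$
has the STRP.

**(1)** We use central extensions of the type introduced by P. Hall [Ha]. Let $V=\bigoplus_{\mathbb Z}\mathbb Z/2$, with basis $(e_i)$. For $J\subseteq\{1,2,\dots\}$, make $V\times\mathbb Z/2$ a group by
$$(u,\epsilon)(v,\epsilon')=\Big(u+v,\ \epsilon+\epsilon'+\sum_{j-i\in J}u_iv_j\Big).$$
The shift $t$ is an automorphism of this group. Let $\Lambda_J$ be the resulting semidirect product with $\mathbb Z$. It is generated by $t$, $a=(e_0,0)$ and the central involution $z=(0,1)$, and $\Lambda_J/\langle z\rangle=\Lambda$.

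The word problem of $\Lambda_J$ is computable from $J$. For $n\ge1$,
$$[a,t^nat^{-n}]=\begin{cases}z&\text{if }n\in J,\\ 1&\text{if }n\notin J.\end{cases}\tag{4}$$

Let $J$ encode the word problem of $H$. Put $\widetilde G=F_2\times F_2\times\Lambda_J\times H$, and let $\widetilde W$ be its word problem. By (4), $J$ is $\widetilde W$-decidable. Since $\widetilde W$ is computable from $J$, it is also $\widetilde W$-decidable. By Corollary 5.3, $\widetilde G$ does not have the STRP.

**(2)** The group $G\times\mathbb Z/2$ has the STRP by Lemma 2.2(c). Take a finite symmetric generating set of $G$ containing $1$, and use the nontrivial elements of its full preimages in $G\times\mathbb Z/2$ and $\widetilde G$. Both Cayley graphs have two vertices above each element of $G$. In both, distinct vertices are adjacent exactly when their images are equal or adjacent. So the graphs are isomorphic.

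**(3)** Suppose that $\Delta=G*\langle s\rangle$, with $s$ of infinite order, has the STRP. The SFT
$$\{x\in\{0,1\}^\Delta:x(sg)\ge x(g)\text{ for all }g\}$$
then contains a projectively isolated subshift $X$ with a point satisfying $x(s)>x(1)$. The $\langle s\rangle$-orbit of this point is infinite, so $X$ is infinite.

We claim that the kernel $N$ of the action on $X$ is trivial. Suppose that it is not. Removing the edge $\{1,s\}$ splits the left Cayley graph of $\Delta$ into two components. One, $\Delta_+$, consists of the elements whose normal form ends in a positive power of $s$. Call the other $\Delta_-$.

The group $N$ contains a cyclically reduced element with at least two syllables. Indeed, if a nontrivial element of $N$ lies in one factor, take its commutator with a nontrivial element of the other. After inverting and cyclically permuting as needed, we get $n\in N$ that begins in $G$ and ends in a positive power of $s$. For any $g\in\Delta$ and large $k$, we have $gn^k\in\Delta_+$ and $gn^{-k}\in\Delta_-$. So each component meets every coset of $N$, and a point of $X$ is determined by its restriction to either component.

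Let $\varphi:Y\to X$ be a factor map from an SFT. Let $r$ bound the radii of both $\varphi$ and the rules of $Y$. Suppose that $y,y'\in Y$ agree on the ball of radius $2r$ about $1$. Let $y''$ equal $y$ on $\Delta_+$ and $y'$ on $\Delta_-$. On every $r$-ball centred in $\Delta_+$ it agrees with $y$, and on every $r$-ball centred in $\Delta_-$ it agrees with $y'$.

Hence $y''\in Y$, and $\varphi(y'')$ agrees with $\varphi(y)$ on $\Delta_+$ and with $\varphi(y')$ on $\Delta_-$. Therefore $\varphi(y)=\varphi(y'')=\varphi(y')$. This makes $X$ finite, a contradiction. So $N$ is trivial.

A word $w$ is thus nontrivial in $\Delta$ exactly when $X$ meets $\{x:x(hw)\ne x(h)\}$ for some $h$. By Lemma 5.1, the set of nontrivial words is enumeration reducible to the word problem of $\Delta$. That word problem is the normal closure of the word problem $W$ of $G$, so it is $\le_e W$. Hence $W$ is $W$-decidable. This contradicts Corollary 5.3, since $G$ has the STRP. ∎

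## 7. Proof of Theorem 4

Doucha [D, Theorem A] proved that generic shadowing implies the STRP for every countable group. We prove the converse.

For a clopen partition $\mathcal P$ of the Cantor space $\mathcal C$, write $\mathcal P(x)$ for the atom containing $x$. An action $\alpha$ has *shadowing* if, for every $\mathcal P$, there are a finer clopen partition $\mathcal P'$ and a finite $E\subseteq G$ with the following property [D, §6]. Whenever
$$\mathcal P'(x_{eg})=\mathcal P'(\alpha(e)x_g)\qquad\text{for all }e\in E,\ g\in G,\tag{5}$$
the configuration $(\mathcal P(x_g))_g$ belongs to the subshift
$$X(\alpha,\mathcal P)=\{(\mathcal P(\alpha(g)x))_{g\in G}:x\in\mathcal C\}.$$

Assume that $G$ has the STRP. The map $X(\cdot,\mathcal P)$ is continuous, because its patterns on any finite window are locally constant. It takes only countably many values on the comeager conjugacy class, since there are only countably many labelled clopen partitions.

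Thus countably many closed fibres of this map cover a comeager set. By the Baire category theorem, the open set $O_{\mathcal P}$ on which $X(\cdot,\mathcal P)$ is locally constant is dense. We show that every $\alpha\in\bigcap_{\mathcal P}O_{\mathcal P}$ has shadowing.

Given $\mathcal P$, choose a finer $\mathcal P'$ and a finite $E\ni1$ such that $X(\cdot,\mathcal P)$ is constant on the basic neighbourhood
$$\mathcal U=\{\beta:\mathcal P'(\beta(e)x)=\mathcal P'(\alpha(e)x)\text{ for all }e\in E,\ x\in\mathcal C\}.$$
Let $Z\subseteq(\mathcal P')^G$ be the SFT with allowed patterns $X(\alpha,\mathcal P')_E$. Choose a homeomorphism $Z\times\mathcal C\to\mathcal C$ that, for each allowed pattern $p$, maps
$$\{z\in Z:z|_E=p\}\times\mathcal C\quad\text{onto}\quad\{x:(\mathcal P'(\alpha(e)x))_{e\in E}=p\}.$$
This is possible because both families are partitions into Cantor sets.

Transport the action $g(z,c)=(gz,c)$ to an action $\beta$ on $\mathcal C$. The image of $(z,c)$ has $\mathcal P'$-itinerary $z$ under $\beta$. Hence $\beta\in\mathcal U$ and $X(\beta,\mathcal P')=Z$.

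If $(x_g)$ satisfies (5), then $(\mathcal P'(x_g))_g\in Z$. Therefore
$$(\mathcal P(x_g))_g\in X(\beta,\mathcal P)=X(\alpha,\mathcal P),$$
and $\alpha$ has shadowing. ∎
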